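\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{definition}[prop]{Definition}
\newtheorem{claim}[prop]{Claim}
\newtheorem{remark}[prop]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\gen}{gen}

\title{A sharp restriction estimate in $\mathbb{Q}_\ell^3$ using formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be a non-archimedean local field of characteristic different from $2$, and let $E$ be the extension operator of a nondegenerate paraboloid in $\F^3$. We show that $\|Ef\|_{L^p(\F^3)}\leq C\|f\|_{L^3}$ for every $p>3$. This is the full range of $p$ in the restriction conjecture. We also reach the full range for anisotropic paraboloids in higher dimensions. The proof is a Bourgain--Guth induction in a weighted $L^2$ space. The weights are valuations of power series at the torsion points of a Lubin--Tate group.
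\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove the three-dimensional restriction conjecture (Conjecture~\ref{conj}) over non-archimedean local fields.

Let $\F$ be such a field, of characteristic $\neq 2$. The main examples are $\mathbb{Q}_\ell$ for any prime $\ell$, and $\mathbb{F}_q((t))$ for odd $q$. Let $\OO$ be the ring of integers, $\varpi$ a uniformizer and $q$ the size of the residue field, so that $|\varpi|=q^{-1}$. Fix an additive character $\chi$ that is trivial on $\OO$ and nontrivial on $\varpi^{-1}\OO$. Throughout, $n=d+1\geq 2$ and $p_n=\frac{2n}{n-1}$.

\begin{definition}
Let $Q$ be a nondegenerate quadratic form on $\F^d$. For an integrable function $f:\OO^d\to\mathbb{C}$, put
\[
Ef(x,t)=\int_{\OO^d}\chi\big(x\cdot\xi+tQ(\xi)\big)f(\xi)\,d\xi,\qquad (x,t)\in\F^d\times\F.
\]
\end{definition}

The conjecture of Stein \cite{Stein} takes the following form over $\F$. We leave aside the boundary case $p=\frac{n+1}{n-1}r'$.

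\begin{conj}\label{conj}
If $p>\frac{2n}{n-1}$ and $p>\frac{n+1}{n-1}r'$, then
\[
\|Ef\|_{L^p(\F^n)}\leq C\|f\|_{L^r(\OO^d)}.
\]
\end{conj}

The example $f=1$ shows that $p>p_n$ is necessary. For the elliptic paraboloid in $\mathbb{R}^3$ and $r=\infty$, Guth \cite{Guth} reached $p>3+1/4$ by polynomial partitioning, Wang \cite{Wang} reached $p>3+3/13$ using brooms, and Wang and Wu \cite{WW} reached $p>22/7$. In 2026, preprints of OpenAI settled the real elliptic case, first in $\mathbb{R}^3$ \cite{OAI1} and then, through local smoothing, in all dimensions \cite{OAI2}. See \cite{XW} for an exposition and \cite{Temur} for the resulting square function estimates. The proof in \cite{OAI2} uses imaginary translations of waves and a quaternionic Monge--Amp\`ere equation, neither of which is available over $\F$.

Hickman and Wright \cite{HW} developed the restriction problem over $\mathbb{Q}_\ell$ and $\mathbb{Z}/N\mathbb{Z}$, and proved the two-dimensional case. The Kakeya conjecture was proved over $\mathbb{Q}_\ell$ by Arsovski \cite{Ars} and in positive characteristic by Salvatore \cite{Sal}. Dhar \cite{Dhar} proved the maximal version over $\mathbb{Z}/N\mathbb{Z}$. To our knowledge, Conjecture~\ref{conj} has been open for every $Q$ when $n\geq 3$.

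Recall that $Q$ is \emph{anisotropic} if it has no nontrivial zero.

\begin{theorem}\label{thm: main}
Conjecture~\ref{conj} holds for every $Q$ when $n=3$, and for every anisotropic $Q$ in any dimension.
\end{theorem}

For instance, let $Q$ be a nondegenerate integral binary form and let $p>3$. Applying the theorem to functions that are constant on cosets of $\ell^k\mathbb{Z}_\ell^2$, we get
\[
\sum_{z\in(\mathbb{Z}/\ell^k)^3}\Big|\ell^{-2k}\sum_{\xi\in(\mathbb{Z}/\ell^k)^2}f(\xi)e^{2\pi i(z_1\xi_1+z_2\xi_2+z_3Q(\xi))/\ell^k}\Big|^p\leq C\Big(\ell^{-2k}\sum_\xi|f(\xi)|^3\Big)^{p/3}
\]
with $C$ independent of $k$.

\begin{remark}
Anisotropic forms are the analogues of definite forms, but over $\F$ they exist only for $n\leq 5$. We do not prove the conjecture for isotropic forms with $n\geq 4$. Such forms have infinitely many null directions, and Subsection~\ref{sub: split} uses that a binary form has only two. Our constants depend on $\F$, so we do not obtain estimates over $\mathbb{Z}/N\mathbb{Z}$ that are uniform in the prime factors of $N$.
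\end{remark}

After a change of variables (see Subsection~\ref{sub: red}), $Q$ has coefficients in $\OO$ and is either anisotropic or equal to $\xi_1\xi_2$. Let $R\geq1$ be an even power of $q$. In the first case, let $\Theta_R$ be the set of balls of radius $R^{-1/2}$ in $\OO^d$. In the second case, let $\Theta_R$ be the set of all axis-parallel rectangles of area $R^{-1}$ in $\OO^2$. Write $f_\theta=f1_\theta$. Theorem~\ref{thm: main} comes from a weighted form of the following square function estimate.

\begin{theorem}\label{thm: sq}
In both cases, for every $\epsilon>0$ and every ball $B_R\subset\F^n$ of radius $R$,
\[
\|Ef\|_{L^{p_n}(B_R)}\leq C_\epsilon R^\epsilon\Big\|\Big(\sum_{\theta\in\Theta_R}|Ef_\theta|^2\Big)^{1/2}\Big\|_{L^{p_n}(B_R)}.
\]
\end{theorem}

To explain the proof, we recall why the broad--narrow argument of Bourgain and Guth \cite{BG} does not give Theorem~\ref{thm: sq} directly. In the narrow case one can pass to a square function over coarse caps. The $L^p$ norm of this square function couples the caps, so they cannot be rescaled one at a time. By duality we may instead study $\int|Ef|^2a$ with $a\in L^n$. The caps now contribute additively and can be rescaled separately. The difficulty moves to the broad case, where we need a weighted multilinear estimate that holds after every rescaling.

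We obtain it by replacing $a$ with a larger weight $w$, which we call \emph{admissible}. Roughly speaking, admissibility is the following property on each parallelepiped. If $w\geq1$ on a nonempty set that has density at least $\lambda$ along every edge-parallel line meeting it, then $w$ is almost as large as $\lambda$ on the whole parallelepiped.

Two examples illustrate the condition. If $w\geq 1$ on a unit ball, then the segments through that ball force $w$ to decay no faster than the reciprocal of the distance. This is what the Nikodym maximal function records. If $w\geq1$ on a product of $n$ sets of density $\lambda$, then $w$ must be almost as large as $\lambda$ everywhere, whether or not a given point lies on a $\lambda$-dense line. Some condition beyond averages along lines is to be expected, because over $\mathbb{R}$ the Mizohata--Takeuchi estimate can fail by a power \cite{MT}.

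The key ingredient is that every $a$ has an admissible majorant with nearly the same $L^n$ norm. Lubin--Tate theory assigns to each $x\in\F/\OO$ an algebraic integer $\zeta_x$ over $\OO$ such that, for a suitably normalized valuation,
\[
v(\zeta_x-\zeta_y)=|x-y|^{-1}.
\]
For any power series $P$ with integral coefficients, the function $\min\{1,v(P(\zeta_{x_1},\dots,\zeta_{x_n}))\}$ turns out to be admissible. A count of generators of modules controls the size of these weights.

Several ideas are borrowed. Evaluating polynomials at torsion points and keeping track of valuations is due to Arsovski \cite{Ars}, and the use of Lubin--Tate groups for this purpose is due to Salvatore \cite{Sal}. Lemma~\ref{lem: size} is modeled on the closure theorem of Nie and Wang \cite{NW} and uses random translations as in \cite{EOT}. The proof of Lemma~\ref{lem: descent} uses the multiplicity count behind the Schwartz--Zippel lemma of \cite{DKSS}. The iteration in Section~\ref{sec: broad} follows \cite{BCT,GuthK}, and Section~\ref{sec: main} adapts two arguments of Tao \cite{Tao}. The potential theory in \cite{OAI2} suggested looking for weights of this kind, but we use no result from that paper.

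\medskip
\textbf{Plan of the paper.} Section~\ref{sec: prel} collects standard facts. In Section~\ref{sec: weights} we define admissible weights and state the existence result, Proposition~\ref{prop: weights}. We estimate the broad part in Section~\ref{sec: broad}, and we prove Theorems~\ref{thm: sq} and~\ref{thm: main} in Sections~\ref{sec: sq} and~\ref{sec: main}. Proposition~\ref{prop: weights} is proved in Section~\ref{sec: formal}, apart from Lemma~\ref{lem: descent}, which occupies Section~\ref{sec: descent}.

\medskip
\textbf{Notation.} Vectors carry the maximum norm, and $\OO$ has measure $1$. Balls are closed and their radii are powers of $q$. Every point of a ball is a center, and two balls of equal radius are equal or disjoint. A ball of radius $\rho^{-1}$ in $\OO^d$ is called a $\rho^{-1}$--cap. For a finite set $X$, its cardinality is $|X|$. Constants, including those implicit in $\lesssim$, may depend on $\F$, $n$, $Q$ and on fixed exponents such as $\epsilon$, $\beta$ and $\gamma$. They never depend on $R$, $f$ or the weight.

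\section{Preliminaries}\label{sec: prel}

\subsection{Normalizing the form}\label{sub: red}
Multiplying $Q$ by a nonzero scalar rescales $t$. A linear change of variables replaces $\OO^d$ by another bounded set, which a dilation moves back inside $\OO^d$. Neither operation affects the truth of Conjecture~\ref{conj}. Every isotropic nondegenerate binary form is equivalent to $\xi_1\xi_2$. So we assume from now on that $Q$ has coefficients in $\OO$ and is either anisotropic or equal to $\xi_1\xi_2$.

\subsection{Wave packets}
Put $G(\eta)=(-\nabla Q(\eta),1)$. Everything in this section comes from the identity
\begin{equation}\label{eq: phase}
x\cdot(\eta+h)+tQ(\eta+h)=x\cdot\eta+tQ(\eta)+(x+t\nabla Q(\eta))\cdot h+tQ(h).
\end{equation}
For an open $\OO$--submodule $\Lambda\subset\OO^d$, let $\Lambda^*=\{y: y\cdot\Lambda\subset\OO\}$ and
\[
S_\Lambda f=\sum_{\theta\in\OO^d/\Lambda}|Ef_\theta|^2.
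\]
We write $S_\rho$ when $\Lambda$ is the ball of radius $\rho^{-1}$, and $S_{\rho_1,\rho_2}$ when $d=2$ and $\Lambda$ is the $\rho_1^{-1}\times\rho_2^{-1}$ rectangle. We also write $\mathbf{S}_Rf=\sum_{\theta\in\Theta_R}|Ef_\theta|^2$. Thus $\mathbf{S}_R=S_{R^{1/2}}$ in the anisotropic case, and $\mathbf{S}_R=\sum_{\rho_1\rho_2=R}S_{\rho_1,\rho_2}$ when $Q=\xi_1\xi_2$.

\begin{lemma}\label{lem: wp}
Let $\theta=\eta+\Lambda\subset\OO^d$.
\begin{enumerate}
\item $S_\Lambda f(x,t)$ is the average of $|Ef(\cdot,t)|^2$ over $x+\Lambda^*$.
\item If $sQ(\Lambda)\subset\OO$, then $|Ef_\theta|$ is invariant under translation by $sG(\eta)$.
\item If $\theta$ is a $\rho^{-1}$--cap, then $|Ef_\theta|$ is constant on balls of radius $\rho$ in $\F^n$.
\item If $1\leq\rho\leq\rho'$, then on each ball of radius $\rho'$ the function $S_{\rho'}f$ equals the average of $S_\rho f$. Also $S_\rho f\leq(\rho'/\rho)^dS_{\rho'}f$.
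\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\Lambda^*$ we have $Ef_\theta(x+y,t)=\chi(y\cdot\eta)Ef_\theta(x,t)$, and different cosets $\theta$ give different characters of $\Lambda^*$. This proves (1). Items (2) and (3) are immediate from \eqref{eq: phase}. Item (4) follows from (1), (3) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Rescaling}\label{sub: resc}
Let $D$ be an invertible diagonal matrix with entries in $\OO$. Suppose that either $D=aI$ and $b=a^2$, or $Q=\xi_1\xi_2$ and $b=\det D$. Then $Q(D\xi)=bQ(\xi)$. For $\theta=\eta+D\OO^d$ and $\tilde f(\xi)=f(\eta+D\xi)$, identity \eqref{eq: phase} gives
\begin{equation}\label{eq: resc}
|Ef_\theta|=|\det D|\,|E\tilde f\circ\Psi|,\qquad \Psi(x,t)=\big(D(x+t\nabla Q(\eta)),\,bt\big).
\end{equation}
The linear map $\Psi$ sends a ball of radius $R$ onto a disjoint union of balls of radius $|b|R$.

\section{Admissible weights}\label{sec: weights}

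\begin{definition}\label{def: adm}
Let $B\subset\F^n$ be a ball and $A\geq1$. A locally constant function $w:B\to[0,\infty)$ is $A$--admissible if the following holds. Let $1\leq j\leq n$, let $\Phi:\OO^j\to B$ be affine, and let $g_1,\dots,g_j$ be nonnegative locally constant functions on $\OO^j$, with $g_i$ independent of the $i$th variable. Then
\begin{equation}\label{eq: adm}
\int_{\OO^j}\big(\min_i g_i\big)\,w\circ\Phi\leq A\,w(\Phi(0))\sum_{i=1}^j\int_{\OO^j}g_i.
\end{equation}
\end{definition}

The $A$--admissible weights include the nonnegative constants. They are preserved by sums, positive multiples, restriction to smaller balls and composition with affine maps. In particular, the rescaling \eqref{eq: resc} preserves them.

Translating in $\OO^j$, we may replace $w(\Phi(0))$ in \eqref{eq: adm} by the minimum of $w$ on $\Gamma=\Phi(\OO^j)$. Taking all $g_i=1$ gives $\avg_\Gamma w\leq nA\min_\Gamma w$. Hence for every $g\geq0$,
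\begin{equation}\label{eq: avg}
(\avg_\Gamma g)\int_\Gamma w\leq nA\int_\Gamma gw.
\end{equation}

\begin{prop}\label{prop: weights}
Let $R=q^k$ with $k\geq1$, and let $a:B_R\to[0,\infty)$ be constant on unit balls. There is a $(2nk+3)$--admissible weight $w\geq a$ on $B_R$ such that
\[
\|w\|_{L^n(B_R)}\lesssim k^3\|a\|_{L^n(B_R)}.
\]
\end{prop}

The proof involves no Fourier analysis and is given in Section~\ref{sec: formal}.

Inequality \eqref{eq: adm} has a minimum on the left and a sum on the right, so it cannot be iterated. Using many more than $n$ functions, we can put a geometric mean on both sides at a small cost.

\begin{lemma}\label{lem: LW}
Let $1\leq j\leq d$ and $N>j$. Let $G_1,\dots,G_N,u_1,\dots,u_{d-j}\in\OO^n$. Suppose that any $j+1$ of the $G_i$, together with all the $u_l$, have determinant of absolute value at least $\kappa>0$.

Let $B$ be a ball of radius $K\rho$, where $K\geq 1$, and let $w$ be $A$--admissible on $B$. Let $g_1,\dots,g_N\geq0$ be functions on $B$ that are constant on balls of radius $\rho$. Suppose that $g_i$ is invariant under translation by $sG_i$ and by every $su_l$, for all $|s|\leq K\rho$. Then
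\[
\int_B\prod_{i=1}^Ng_i^{1/N}\,w\leq C_NA\kappa^{-1}K^{n^2/N}\prod_{i=1}^N(\avg_Bg_i)^{1/N}\int_Bw.
\]
\end{lemma}

\begin{proof}
We may assume that $\avg_Bg_i=1$ for all $i$, so that $g_i\leq K^n$. At each point, bound the $j$ largest values by $K^n$ and the others by the $(j+1)$st largest. This gives
\begin{equation}\label{eq: sorted}
\prod_ig_i^{1/N}\leq K^{n^2/N}\Big(1+\sum_{|I|=j+1}\min_{i\in I}g_i\Big).
\end{equation}
Fix $I$ and $s\in\F$ with $|s|=K\rho$. The $n$ vectors $sG_i$ $(i\in I)$ and $su_l$ generate an $\OO$--module whose cosets $\Gamma$ partition $B$. Each $\Gamma$ has at least a fraction $\kappa$ of the measure of $B$, so $\min_\Gamma w\leq\kappa^{-1}\avg_Bw$.

Apply \eqref{eq: adm} to $\Gamma$, parametrized by these $n$ vectors. Attach $g_i$ to the direction $G_i$, and attach any one of the $g_i$, $i\in I$, to each direction $u_l$. We obtain
\[
\int_\Gamma\big(\min_{i\in I}g_i\big)w\leq nA\kappa^{-1}(\avg_Bw)\sum_{i\in I}\int_\Gamma g_i.
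\]
The sum of the right-hand side over $\Gamma$ is at most $n^2A\kappa^{-1}\int_Bw$. Now use \eqref{eq: sorted}.
\end{proof}

\section{Estimating the broad part}\label{sec: broad}

Let $H\subset\F^d$ be an affine subspace of dimension $j\geq1$ that meets $\OO^d$, and let $H_0$ be the parallel linear subspace. Choose an $\OO$--basis $h_1,\dots,h_d$ of $\OO^d$ whose first $j$ vectors span $H_0$. Put
\[
\Delta=\big|\det\big(\nabla Q(h_i)\cdot h_l\big)_{i,l\leq j}\big|\leq 1.
\]
In this section we assume that $\Delta>0$, that $f$ is supported within distance $R^{-1/2}$ of $H$, and that $w$ is $A$--admissible on $B_R$.

Fix $0<\gamma<1$ and set
\[
N=\lceil n^2/\gamma\rceil,\qquad \delta=\frac{\gamma}{2d(N+6)}.
\]
Let $K$ and $K_0$ be the least powers of $q$ with $K\geq R^\delta$ and $K_0\geq R^{\delta^2}$. We take $R$ large enough that $K_0^2\leq K\leq R^{1/2}$. The letter $\sigma$ denotes a $K^{-1}$--cap that meets $H$. These caps cover the support of $f$. For each of them we fix $\eta_\sigma\in\sigma\cap H$.

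\begin{definition}
A sequence $\sigma_1,\sigma_2,\dots$ is transverse if each $\eta_{\sigma_l}$ is at distance greater than $K_0^{-1}$ from the affine span of every nonempty set of at most $j$ earlier points $\eta_{\sigma_i}$.

Let $B\subset B_R$ be a ball of radius $K$, so that each $|Ef_\sigma|$ is constant on $B$. A cap $\sigma$ is significant for $B$ if $|Ef_\sigma|\geq K^{-d}\max_{\sigma'}|Ef_{\sigma'}|$ on $B$. The ball $B$ is broad if there is a transverse sequence of $N$ significant caps, and narrow otherwise.
\end{definition}

\begin{lemma}\label{lem: narrow}
If $B$ is narrow, there is a set $\mathcal{H}(B)$ of at most $N^j$ affine subspaces of $H$, each of dimension $j-1$ and meeting $\OO^d$, with the following property. If $\Omega$ is a union of $K_0^{-1}$--caps that meet no member of $\mathcal{H}(B)$, then
\[
\int_B|E(f1_\Omega)|^2w\leq nA\int_BS_{K_0}f\cdot w.
\]
\end{lemma}

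\begin{proof}
Take a longest transverse sequence of significant caps. It has fewer than $N$ terms. For each nonempty set of at most $j$ of its points $\eta_{\sigma_i}$, choose a $(j-1)$--dimensional affine subspace of $H$ containing that set. These subspaces form $\mathcal{H}(B)$.

By maximality, every significant cap lies in a $K_0^{-1}$--cap that meets a member of $\mathcal{H}(B)$. So $\Omega$ contains no significant cap, and on $B$ we have
\[
|E(f1_\Omega)|^2\leq\max_\sigma|Ef_\sigma|^2\leq S_Kf=\avg_BS_{K_0}f.
\]
Apply \eqref{eq: avg}.
\end{proof}

\begin{lemma}\label{lem: broad}
We have
\[
\sum_{B\ \mathrm{broad}}\int_B|Ef|^2w\lesssim(A/\Delta)^{1/\delta}R^\gamma\int_{B_R}S_{R^{1/2}}f\cdot w.
\]
\end{lemma}

\begin{proof}
On a broad ball, $|Ef|^2\leq K^{4d}\prod_{i=1}^N|Ef_{\sigma_i}|^{2/N}$ for some transverse sequence. There are at most $K^{dN}$ such sequences. Fix one, write $f_i=f_{\sigma_i}$ and $\eta_i=\eta_{\sigma_i}$, and put
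\[
I(\rho)=\int_{B_R}\prod_{i=1}^N(S_\rho f_i)^{1/N}w.
\]
Since $S_Kf_i=|Ef_i|^2$, we need to bound $I(K)$.

\emph{Transversality.} Let $h_1^*,\dots,h_d^*$ be the dual basis. Put $G_i=G(\eta_i)$ and $u_l=(h_{j+l}^*,0)$. Take $i_0<\dots<i_j$. Subtracting $G_{i_0}$ from the other vectors, we see that the determinant of $G_{i_0},\dots,G_{i_j},u_1,\dots,u_{d-j}$ has absolute value
\[
\big|\det\big(\nabla Q(\eta_{i_a}-\eta_{i_0})\cdot h_l\big)_{a,l\leq j}\big|=\Delta\,|\det M|.
\]
Here $M$ expresses the vectors $\eta_{i_a}-\eta_{i_0}$ in the basis $h_1,\dots,h_j$. A change of $\OO$--basis makes $M$ triangular. The absolute values of its diagonal entries are then the distances from $\eta_{i_a}$ to the affine span of $\eta_{i_0},\dots,\eta_{i_{a-1}}$. So the determinant hypothesis of Lemma~\ref{lem: LW} holds with $\kappa=\Delta K_0^{-d}$.

\emph{Invariance.} Let $K\leq\rho\leq R^{1/2}/K$ and $|s|\leq K\rho$. Let $\theta\subset\sigma_i$ be a $\rho^{-1}$--cap with center $\eta$. Then $|s|\leq\rho^2$ and $|sG_i-sG(\eta)|\leq\rho$. By Lemma~\ref{lem: wp}(2) and (3), $|Ef_\theta|$ is invariant under translation by $sG_i$. The function $\xi\mapsto h^*_{j+l}\cdot\xi$ is constant on $H$, and $|s|\leq R^{1/2}$. Hence $\chi(sh^*_{j+l}\cdot\xi)$ is constant on the support of $f$, and $|Ef_\theta|$ is also invariant under translation by $su_l$.

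\emph{Iteration.} We can therefore apply Lemma~\ref{lem: LW} with $g_i=S_\rho f_i$ on every ball of radius $K\rho$ in $B_R$. With Lemma~\ref{lem: wp}(4), this gives
\[
I(\rho)\leq C_NA\Delta^{-1}K_0^dK^{n^2/N}I(K\rho).
\]
Define $m$ by $K^m\leq R^{1/2}<K^{m+1}$, so that $1\leq m\leq1/\delta$. Use the last inequality for $\rho=K,\dots,K^{m-1}$, and then use $S_{K^m}f_i\leq K^dS_{R^{1/2}}f$. We get
\[
I(K)\lesssim(A/\Delta)^{1/\delta}R^{d\delta+\gamma/2}K^d\int_{B_R}S_{R^{1/2}}f\cdot w.
\]
Finally, $K^{4d+dN+d}R^{d\delta}\lesssim R^{d(N+6)\delta}=R^{\gamma/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm: sq}}\label{sec: sq}

We prove the following weighted estimate.

\begin{prop}\label{prop: sq}
For each $\epsilon>0$ there is a constant $C$ such that, for every even power $R\geq 1$ of $q$ and every $A$--admissible weight $w$ on $B_R$,
\[
\int_{B_R}|Ef|^2w\leq CA^CR^\epsilon\int_{B_R}\mathbf{S}_Rf\cdot w.
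\]
\end{prop}

To deduce Theorem~\ref{thm: sq}, note that the exponent dual to $p_n/2$ is $n$. There is a function $a\geq0$, constant on unit balls, with $\|a\|_{L^n(B_R)}=1$ and $\int_{B_R}|Ef|^2a=\|Ef\|^2_{L^{p_n}(B_R)}$. For $R>1$, Proposition~\ref{prop: weights} gives an $O(\log R)$--admissible weight $w$ such that
\begin{equation}\label{eq: dual}
\|Ef\|^2_{L^{p_n}(B_R)}\leq\int_{B_R}|Ef|^2w,\qquad\|w\|_{L^n(B_R)}\lesssim(\log R)^3.
\end{equation}
Proposition~\ref{prop: sq} and H\"older's inequality now give the theorem.

\subsection{The anisotropic case}
The next lemma does not assume that $Q$ is anisotropic on all of $\F^d$.

\begin{lemma}\label{lem: aniso}
For each $\epsilon>0$ there is a constant $C$ with the following property. Let $H$ be an affine subspace meeting $\OO^d$, and suppose that $|Q(h)|\geq\mu|h|^2$ on $H_0$, where $0<\mu\leq1$. If $f$ is supported within distance $R^{-1/2}$ of $H$ and $w$ is $A$--admissible on $B_R$, then
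\[
\int_{B_R}|Ef|^2w\leq C(A/\mu)^CR^\epsilon\int_{B_R}S_{R^{1/2}}f\cdot w.
\]
\end{lemma}

\begin{proof}
Let $P(j,\beta)$ be the assertion for $\dim H=j$ and $\epsilon=\beta$. When $j=0$, the function $f$ is supported in one $R^{-1/2}$--cap and there is nothing to prove. Let $j\geq1$, and assume $P(j-1,\epsilon)$ for every $\epsilon>0$. By the Cauchy--Schwarz inequality, $P(j,d/2)$ holds, and bounded values of $R$ need no further argument.

Assume $P(j,\beta)$, fix $0<\gamma<1$, and use the parameters of Section~\ref{sec: broad}. The matrix $\mathsf{M}$ that defines $\Delta$ satisfies $|\mathsf{M}y|\,|y|\geq|y\cdot\mathsf{M}y|\geq|2|\mu|y|^2$. Hence $\Delta\geq(|2|\mu)^j$, and Lemma~\ref{lem: broad} bounds the contribution of the broad balls.

Let $B$ be narrow. Assign each $K_0^{-1}$--cap that meets a member of $\mathcal{H}(B)$ to one such member $H'$. Let $f_{H'}$ be the restriction of $f$ to the caps assigned to $H'$. Apply $P(j-1,\beta/2)$ to $f_{H'}$ on each ball of radius $K_0^2$ in $B$. The remaining caps are covered by Lemma~\ref{lem: narrow}. As $|\mathcal{H}(B)|\lesssim1$, we obtain
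\[
\int_B|Ef|^2w\lesssim(A/\mu)^CK_0^{\beta}\int_BS_{K_0}f\cdot w.
\]
Sum over the narrow balls and enlarge the domain on the right to $B_R$.

Now rescale each $K_0^{-1}$--cap that meets $H$, using \eqref{eq: resc} with $\eta\in H$. The new radius is $R/K_0^2$, the new function is supported within distance $(R/K_0^2)^{-1/2}$ of $H_0$, and the new weight is $A$--admissible. By $P(j,\beta)$,
\[
\int_{B_R}S_{K_0}f\cdot w\lesssim(A/\mu)^C(R/K_0^2)^\beta\int_{B_R}S_{R^{1/2}}f\cdot w.
\]
The total loss is $(A/\mu)^C(R^\gamma+R^\beta K_0^{-\beta})$, with a larger $C$. So $P(j,\beta)$ implies $P(j,\max\{\gamma,(1-\delta^2)\beta\})$. Since $\delta$ does not depend on $\beta$, finitely many repetitions give $P(j,\gamma)$.
\end{proof}

If $Q$ is anisotropic, then $|Q(h)|\gtrsim|h|^2$ on $\F^d$ by compactness. Taking $H=\F^d$ proves Proposition~\ref{prop: sq} in this case.

\subsection{The case $Q=\xi_1\xi_2$}\label{sub: split}
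As in work on the real hyperbolic paraboloid \cite{CL}, we treat strips along the two null directions by rescaling.

Let $P(\beta)$ be the assertion of Proposition~\ref{prop: sq} with $\epsilon=\beta$. The Cauchy--Schwarz inequality gives $P(1)$. Fix $0<\gamma<1$ and assume $P(\beta)$ for some $\beta\geq\gamma$. If $\rho_1\rho_2\leq R$ is an even power of $q$, then \eqref{eq: resc} and $P(\beta)$ give
\begin{equation}\label{eq: splitresc}
\int_{B_R}S_{\rho_1,\rho_2}f\cdot w\lesssim A^C\Big(\frac{R}{\rho_1\rho_2}\Big)^\beta\int_{B_R}\mathbf{S}_Rf\cdot w.
\end{equation}

We use Section~\ref{sec: broad} with $H=\F^2$, for which $\Delta=1$. Since $S_{R^{1/2}}f\leq\mathbf{S}_Rf$, Lemma~\ref{lem: broad} handles the broad balls. Let $C_1\geq1$ be the constant of Lemma~\ref{lem: aniso} for $\epsilon=\gamma/4$. Let $K_1$ be the least even power of $q$ with $K_1\geq K_0^{\gamma/(2C_1)}$. For large $R$ we have $K_1\leq K_0$.

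Let $B$ be narrow. Then $\mathcal{H}(B)$ consists of at most $N^2$ lines. Call a line with unit direction vector $(e_1,e_2)$ \emph{almost null} if $|e_1e_2|\leq K_1^{-1}$. The $K_0^{-1}$--caps that meet such a line lie in a single $1\times K_1^{-1}$ or $K_1^{-1}\times1$ rectangle. Let $\Omega_1$ and $\Omega_2$ be the unions of these horizontal and vertical rectangles. Their intersection consists of at most $N^4$ caps of radius $K_1^{-1}$. By inclusion--exclusion,
\[
|E(f1_{\Omega_1\cup\Omega_2})|^2\lesssim S_{1,K_1}f+S_{K_1,1}f+S_{K_1,K_1}f.
\]

A $K_0^{-1}$--cap outside $\Omega_1\cup\Omega_2$ either meets a line of $\mathcal{H}(B)$ that is not almost null, or meets no line of $\mathcal{H}(B)$. Group the caps of the first kind by line, and apply Lemma~\ref{lem: aniso} with $\mu=K_1^{-1}$ on balls of radius $K_0^2$. The loss is
\[
C_1(AK_1)^{C_1}K_0^{\gamma/2}\lesssim A^{C_1}K_0^\gamma.
\]
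Apply Lemma~\ref{lem: narrow} to the caps of the second kind. Altogether,
\[
\int_B|Ef|^2w\lesssim\int_B\big(S_{1,K_1}f+S_{K_1,1}f+S_{K_1,K_1}f+A^{C_1}K_0^\gamma S_{K_0,K_0}f\big)w.
\]
Sum over $B$ and apply \eqref{eq: splitresc} to each term. Since $\gamma\leq\beta$ and $K_1\leq K_0$, the total loss is $\lesssim A^C(R^\gamma+R^\beta K_1^{-\beta})$.

We have $K_1\geq R^c$, where $c>0$ depends only on $\gamma$ and $\F$. So $P(\beta)$ implies $P(\max\{\gamma,(1-c)\beta\})$, and finitely many repetitions give $P(\gamma)$. This finishes the proof of Proposition~\ref{prop: sq}.

\section{Proof of Theorem~\ref{thm: main}}\label{sec: main}

\subsection{The local estimate}
Let $\mathbb{E}_\rho f$ be the function obtained by averaging $f$ over each $\rho^{-1}$--cap. If $|(x,t)|\leq\rho$, then $\chi(x\cdot\xi+tQ(\xi))$ is constant on these caps. Hence
\begin{equation}\label{eq: cond}
Ef(x,t)=E(\mathbb{E}_\rho f)(x,t)\qquad\text{for }|(x,t)|\leq\rho.
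\end{equation}
If $\theta$ is a $\rho^{-1}$--cap with center $\eta$, then \eqref{eq: phase} gives
\begin{equation}\label{eq: packet}
|E1_\theta(x,t)|=\rho^{-d}\,1_{\{|x+t\nabla Q(\eta)|\leq\rho\}}\qquad\text{for }|t|\leq\rho^2.
\end{equation}

\begin{lemma}\label{lem: local}
For every $\epsilon>0$ and every ball $B_\rho$ with $\rho\geq q$, we have $\|Ef\|_{L^{p_n}(B_\rho)}\lesssim\rho^\epsilon\|f\|_{L^{p_n}}$.
\end{lemma}

\begin{proof}
By modulating $f$, we may center $B_\rho$ at the origin. By \eqref{eq: cond}, we may assume that $f=\mathbb{E}_\rho f$. Let $R=\rho^2$, let $B_R\supset B_\rho$, and choose $w$ as in \eqref{eq: dual}, with $A\lesssim\log R$.

Let $S_\Lambda$ be one of the $O(\log R)$ summands of $\mathbf{S}_R$. Then $|Q|\leq R^{-1}$ on $\Lambda$. For $\theta=\eta+\Lambda$, Lemma~\ref{lem: wp}(2) shows that $|Ef_\theta|$ is constant along every line in $B_R$ with direction $G(\eta)$. Apply \eqref{eq: adm} with $j=1$ on each of these lines and sum over $\theta$. Then use Lemma~\ref{lem: wp}(1) and \eqref{eq: avg} on the cosets of $\Lambda^*$. For every $|t|\leq R$, we get
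\[
\int_{B_R}S_\Lambda f\cdot w\leq AR\int_{|x|\leq R}S_\Lambda f(x,t)w(x,t)\,dx\leq nA^2R\int_{|x|\leq R}|Ef(x,t)|^2w(x,t)\,dx.
\]
Average over the set $\{|t|=R\}$, which has measure at least $R/2$. By \eqref{eq: dual}, Proposition~\ref{prop: sq} and H\"older's inequality,
\[
\|Ef\|_{L^{p_n}(B_R)}\lesssim R^{\epsilon/2}\|Ef\|_{L^{p_n}(\{|t|=R\})}.
\]

When $|t|=R$, the sets in \eqref{eq: packet} have bounded overlap, because $\nabla Q$ is an invertible linear map. Writing $f(\theta)$ for the value of $f$ on the $\rho^{-1}$--cap $\theta$, we conclude that
\[
\int_{|t|=R}\int|Ef|^{p_n}\,dx\,dt\lesssim\rho^{2+d-dp_n}\sum_\theta|f(\theta)|^{p_n}=\rho^{2n-dp_n}\|f\|_{L^{p_n}}^{p_n}=\|f\|_{L^{p_n}}^{p_n}.\qedhere
\]
\end{proof}

\subsection{Removing the $\epsilon$}

\begin{lemma}\label{lem: sparse}
Let $\rho\geq q$. Let $B^1,B^2,\dots$ be at most $M$ balls of radius $\rho$ whose centers $z_i$ are at mutual distance at least $(M\rho)^2$. Then for every $\epsilon>0$,
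\[
\sum_i\int_{B^i}|Ef|^{p_n}\lesssim\rho^\epsilon\|f\|_{L^{p_n}}^{p_n}.
\]
\end{lemma}

\begin{proof}
We first check that $|E1_\theta(z)|\lesssim|z|^{-d/2}$ when $\theta$ is a $\rho^{-1}$--cap and $z=(x,t)$ satisfies $|z|\geq\rho^2$. Let $\rho'$ be the least power of $q$ with $\rho'^2\geq|z|$, so that $\rho\leq\rho'<|z|$. Split $\theta$ into caps of radius $1/\rho'$ and use \eqref{eq: packet}. If $|x|>|t|$, no cap contributes. Otherwise $|t|=|z|$ and only $O(1)$ caps contribute. This proves the bound.

Put $e_i(\xi)=\chi(z_i\cdot(\xi,Q(\xi)))$ and $U_if=\mathbb{E}_\rho(e_if)$. For $i\neq l$, the operator $U_iU_l^*=\mathbb{E}_\rho(e_i\bar e_l)\,\mathbb{E}_\rho$ has norm $\lesssim\rho^d|z_i-z_l|^{-d/2}\leq M^{-1}$ on $L^2$. By Schur's test, $\sum_i\|U_if\|_{L^2}^2\lesssim\|f\|_{L^2}^2$. Interpolation with $\|U_if\|_{L^\infty}\leq\|f\|_{L^\infty}$ gives
\[
\sum_i\|U_if\|_{L^{p_n}}^{p_n}\lesssim\|f\|_{L^{p_n}}^{p_n}.
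\]
By \eqref{eq: cond}, $Ef(z_i+z)=E(U_if)(z)$ for $|z|\leq\rho$. Apply Lemma~\ref{lem: local} to each $U_if$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $\|f\|_{L^{p_n}}=1$. Then $|Ef|\leq1$, and $Ef$ is constant on unit balls. Let $X$ be a set of $M$ unit balls on which $|Ef|>\lambda$. Fix an integer $J\geq3$. Put $\rho_0=q$, and let $\rho_{l+1}$ be the least power of $q$ that is at least $(M\rho_l)^2$.

For $0\leq l<J$, call a ball of radius $\rho_l$ \emph{heavy} if it contains a member of $X$, and contains at least a fraction $M^{-1/J}$ of the members of $X$ in the surrounding ball of radius $\rho_{l+1}$. Since $|X|=M$, every member of $X$ lies in a heavy ball for some $l<J$. A ball of radius $\rho_{l+1}$ contains at most $M^{1/J}$ heavy balls of radius $\rho_l$. So for each $l$, the heavy balls split into at most $M^{1/J}$ families to which Lemma~\ref{lem: sparse} applies. Taking $\epsilon$ small in terms of $J$, we get
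\[
\lambda^{p_n}M\lesssim JM^{1/J}\rho_J^\epsilon\leq C_JM^{2/J}.
\]
Thus $\{|Ef|>\lambda\}$ has measure at most $C_J\lambda^{-p_nJ/(J-2)}$. As $J$ is arbitrary, $E$ is bounded from $L^{p_n}$ to $L^p$ for every $p>p_n$. Interpolation with the $L^1\to L^\infty$ bound, together with H\"older's inequality on $\OO^d$, gives the range in Conjecture~\ref{conj}.
\end{proof}

\section{Formal groups}\label{sec: formal}

We now prove Proposition~\ref{prop: weights}. By translation, $B_R$ is centered at the origin. Put $Z=\varpi^{-k}\OO/\OO$, so that $|Z|=R$. We identify $Z^n$ with the set of unit balls in $B_R$.

\begin{theorem}[Lubin--Tate \cite{LT}]\label{thm: LT}
There are a commutative formal group law $X\oplus Y\in X+Y+XY\OO[[X,Y]]$ and series $[b](T)\in T\OO[[T]]$, for $b\in\OO$, with the following properties.
\begin{enumerate}
\item They make the maximal ideal of the ring of integers of any finite extension of $\F$ into an $\OO$--module, and $[\varpi](T)=\varpi T+T^q$.
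\item The roots of $[\varpi^k]$ form a module isomorphic to $\OO/\varpi^k\OO$.
\item A root with annihilator $\varpi^i\OO$, $i\geq1$, satisfies an Eisenstein polynomial over $\OO$ of degree $(q-1)q^{i-1}$.
\end{enumerate}
\end{theorem}

Let $\oo$ be the ring of integers of the field generated over $\F$ by these roots. It is a complete discrete valuation ring, with maximal ideal $\mathfrak{m}$. Normalize its valuation by $v(\varpi)=(q-1)/q$. Fix an $\OO$--module isomorphism $x\mapsto\zeta_x$ from $Z$ onto the roots. By (3), $v(\zeta_x)=|x|^{-1}$ for $x\neq0$ in $Z$. Since $(X\oplus Y)-Y$ is $X$ times a unit, we get
\begin{equation}\label{eq: key}
v(\zeta_x-\zeta_y)=v(\zeta_{x-y})=|x-y|^{-1}\qquad\text{for distinct }x,y\in Z.
\end{equation}
For $z\in Z^j$ and $P\in\oo[[T_1,\dots,T_j]]$, write $\zeta_z=(\zeta_{z_1},\dots,\zeta_{z_j})$ and
\[
V_P(z)=\min\{1,v(P(\zeta_z))\}.
\]

\subsection{Admissibility}

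\begin{lemma}\label{lem: descent}
Let $P\in\oo[[T_1,\dots,T_j]]$. Let $g_1,\dots,g_j\geq0$ be functions on $Z^j$, with $g_i$ independent of $z_i$. Then
\[
\sum_{z\in Z^j}\big(\min_ig_i(z)\big)V_P(z)\leq(2jk+3)V_P(0)\sum_{i=1}^j\sum_{z\in Z^j}g_i(z).
\]
\end{lemma}

We prove this in Section~\ref{sec: descent}. Let $\mathcal{A}=\oo[[T_1,\dots,T_n]]$. For a nonempty set $X\subset Z^n$, define
\[
\mathcal{I}(X)=\{P\in\mathcal{A}:P(\zeta_x)=0\text{ for all }x\in X\},\qquad w_X(z)=\min_{P\in\mathcal{I}(X)}V_P(z).
\]
The minimum exists because $v$ is discrete. We have $0\leq w_X\leq1$, and $w_X=1$ on $X$.

\begin{lemma}\label{lem: admis}
The weight $w_X$ is $(2nk+3)$--admissible on $B_R$.
\end{lemma}

\begin{proof}
Let $\Phi$ and $g_i$ be as in Definition~\ref{def: adm}. Choose $P\in\mathcal{I}(X)$ with $V_P(\Phi(0))=w_X(\Phi(0))$. Since $w_X\leq V_P$, it is enough to prove \eqref{eq: adm} for $V_P$.

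In the variable $z=\varpi^{-k}y$, the $l$th coordinate of $\Phi(y)$ is $c_l+\sum_ib_{li}z_i$, with $|c_l|\leq R$ and $b_{li}\in\OO$. Let $\tilde P\in\oo[[T_1,\dots,T_j]]$ be obtained by substituting
\[
\zeta_{c_l}\oplus[b_{l1}](T_1)\oplus\dots\oplus[b_{lj}](T_j)
\]
for the $l$th variable of $P$. The substitution converges because the constant terms lie in $\mathfrak{m}$. Then $V_P(\Phi(y))=V_{\tilde P}(z)$.

This function is constant on cosets of $\varpi^k\OO^j$. Averaging each $g_i$ over those cosets does not decrease the left side of \eqref{eq: adm} and does not change the right side. Now apply Lemma~\ref{lem: descent} to $\tilde P$.
\end{proof}

\subsection{The size of the weights}

\begin{lemma}\label{lem: size}
For $0<s\leq1$, we have $|\{z\in Z^n:w_X(z)\geq s\}|\lesssim k^{n+1}s^{-n}|X|$.
\end{lemma}

\begin{proof}
For $Y\subset Z^n$, let
\[
\mathcal{J}(Y)=\{P\in\mathcal{A}:v(P(\zeta_y))\geq s\text{ for all }y\in Y\}.
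\]
Let $\gen(Y)$ be the least number of generators of the $\oo$--module $\mathcal{A}/\mathcal{J}(Y)$. Since $\oo$ is a principal ideal domain, passing to a submodule or a quotient never increases the number of generators needed.

The module $\mathcal{A}/\mathcal{J}(Y\cup Y')$ embeds in the direct sum of $\mathcal{A}/\mathcal{J}(Y)$ and $\mathcal{A}/\mathcal{J}(Y')$, so $\gen$ is subadditive. The substitution $T_l\mapsto T_l\oplus\zeta_{c_l}$ is an automorphism of $\mathcal{A}$, so $\gen(Y+c)=\gen(Y)$.

From now on let $Y=\{w_X\geq s\}$. Then $\mathcal{I}(X)\subset\mathcal{J}(Y)$, and $\mathcal{A}/\mathcal{I}(X)$ embeds in $\oo^X$. Hence $\gen(Y)\leq|X|$. If we take $M$ independent random translates of $Y$, the expected number of points of $Z^n$ left uncovered is at most $R^n\exp(-M|Y|/R^n)$. So $O(kR^n/|Y|)$ translates cover $Z^n$, and
\begin{equation}\label{eq: upper}
\gen(Z^n)\lesssim\frac{kR^n|X|}{|Y|}.
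\end{equation}

For a lower bound, let $D\geq1$ be the largest power of $q$ with $nkD<sR$, or $D=1$ if there is none. Then $sR/(qnk)\leq D\leq R$. Let $Z_0\subset Z$ contain one point from each of the $D$ balls of radius $R/D$. For $z\in Z_0$, \eqref{eq: key} gives
\[
\sum_{z'\in Z_0\setminus\{z\}}v(\zeta_z-\zeta_{z'})=\sum_{i=1}^{\log_qD}\frac{q^i-q^{i-1}}{q^iR/D}\leq\frac{D\log_qD}{R}<\frac sn.
\]
Let $\mathcal{P}\subset\mathcal{A}$ be the free module of polynomials of degree less than $D$ in each variable. If $P\in\mathcal{P}\cap\mathcal{J}(Z^n)$, then Lagrange interpolation at the points $\zeta_z$, $z\in Z_0^n$, shows that every coefficient of $P$ has positive valuation. So $\mathcal{P}\cap\mathcal{J}(Z^n)\subset\mathfrak{m}\mathcal{P}$. The image of $\mathcal{P}$ in $\mathcal{A}/\mathcal{J}(Z^n)$ therefore maps onto $\mathcal{P}/\mathfrak{m}\mathcal{P}$, and
\[
\gen(Z^n)\geq D^n\gtrsim(sR/k)^n.
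\]
Comparing with \eqref{eq: upper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: weights}]
The points where $w_X<R^{-1}$ contribute at most $1$ to $\|w_X\|_{L^n}^n$. Summing Lemma~\ref{lem: size} over the remaining $O(k)$ dyadic levels gives $\|w_X\|_{L^n}^n\lesssim k^{n+2}|X|$.

Normalize $\max a=1$, so that $\|a\|_{L^n}\geq1$. Put $X_l=\{a>2^{-l}\}$ and
\[
w=R^{-1}+\sum_{l=1}^{\lceil\log_2R\rceil}2^{1-l}w_{X_l}.
\]
Then $w\geq a$, and $w$ is $(2nk+3)$--admissible by Lemma~\ref{lem: admis}. The constant term has norm $1$ in $L^n(B_R)$. Each of the other $O(k)$ terms has norm $\lesssim k^22^{-l}|X_l|^{1/n}\leq k^2\|a\|_{L^n}$.
\end{proof}

\section{Proof of Lemma~\ref{lem: descent}}\label{sec: descent}

If $V_P(0)=1$, the lemma is trivial. So assume that $v_0=v(P(0))<1$. For $a\in Z^j$, expand
\[
P(\zeta_a+T)=\sum_\alpha P_\alpha(a)T^\alpha,\qquad P_\alpha(a)\in\oo,
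\]
using ordinary addition. For $r\in(0,\infty)^j$, put
\[
W(a,r)=\min_\alpha\big(v(P_\alpha(a))+\alpha\cdot r\big).
\]
An exponent that attains the minimum is called \emph{optimal} at $(a,r)$. Since $P\neq0$, only finitely many exponents can be optimal as $r$ ranges over a compact subset of $(0,\infty)^j$.

A \emph{box} is a product $D=D_1\times\dots\times D_j$ of balls in $Z$, of radii $\rho_i\in\{1,q,\dots,R\}$. Note that $|D_i|=\rho_i$. Put $\nu=\min_ig_i$ and
\[
\nu(D)=\sum_{z\in D}\nu(z),\qquad F_i(D)=\frac1{\rho_i}\sum_{z\in D}g_i(z),\qquad m(D)=1+\sum_i\log_q\rho_i.
\]
We pass from $Z^j$ to its points by splitting one side of a box at a time. The order of the splittings is chosen according to the numbers $F_i(D)$.

\begin{claim}\label{claim}
Let $D$ be a box, $a\in D$ and $r\in(0,\infty)^j$. Suppose that $r_i<\rho_i^{-1}$ whenever $\rho_i>1$. If $\alpha$ is optimal at $(a,r)$, then
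\[
\sum_{z\in D}\nu(z)V_P(z)\leq\nu(D)W(a,r)+m(D)\sum_i\alpha_iF_i(D).
\]
\end{claim}

The claim implies the lemma. Take $D=Z^j$, $a=0$ and $r_i=(2R)^{-1}$. Then $W(a,r)\leq v_0$, so an optimal exponent has $\sum_i\alpha_i\leq2Rv_0$. Since $m(D)=jk+1$, the right side in the claim is at most $(2jk+3)v_0\sum_i\sum_zg_i(z)$.

\begin{proof}[Proof of Claim~\ref{claim}]
We induct on $m=m(D)$. We may assume that $\nu(D)>0$. Put $s_i=F_i(D)/\nu(D)$. Since $\nu\leq g_i$, we have $s_i\geq\rho_i^{-1}$. Our goal is the bound $\nu(D)\big(W(a,r)+m\,\alpha\cdot s\big)$.

If $m=1$, then $D=\{a\}$ and all $s_i\geq1$. Therefore
\[
V_P(a)\leq W(a,r+s)\leq W(a,r)+\alpha\cdot s.
\]
Now let $m>1$.

\textbf{Step 1.} We move $r$ in the direction $s$. Let
\[
\tau=\min_{i:\,\rho_i>1}\frac{\rho_i^{-1}-r_i}{s_i}\in(0,1].
\]
After relabeling, the minimum is attained at $i=1$. We have $W(a,r+\tau s)\leq W(a,r)+\alpha\cdot s$. If $\beta$ is optimal at $(a,r+\tau s)$, then adding the inequalities that express the optimality of $\alpha$ and of $\beta$ gives $\beta\cdot s\leq\alpha\cdot s$.

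Let $r'$ be obtained from $r+\tau s$ by decreasing every coordinate except the first by a small positive amount. If this amount is small enough, then $r'$ has positive coordinates, and every exponent optimal at $(a,r')$ is optimal at $(a,r+\tau s)$. Now $r_1'=\rho_1^{-1}$, while $r_i'<\rho_i^{-1}$ for each $i\geq2$ with $\rho_i>1$. Choose $\beta=(\beta_1,\beta')$ optimal at $(a,r')$ with $\beta_1$ as large as possible. Then
\begin{equation}\label{eq: move}
W(a,r')\leq W(a,r)+\alpha\cdot s,\qquad\beta\cdot s\leq\alpha\cdot s.
\end{equation}

\textbf{Step 2.} We split $D_1$ into $q$ balls of radius $\rho_1/q$. This splits $D$ into boxes $D^1,\dots,D^q$. Choose $a^c\in D^c$ that agrees with $a$ except possibly in the first coordinate. By \eqref{eq: key}, there is $u\in\oo$ with $v(u)=\rho_1^{-1}$, and the elements
\[
u_c=(\zeta_{a_1^c}-\zeta_{a_1})/u,\qquad 1\leq c\leq q,
\]
lie in $\oo$ and are distinct modulo $\mathfrak{m}$.

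The expansion of $P$ at $\zeta_{a^c}$ comes from the expansion at $\zeta_a$ by the substitution $T_1\mapsto T_1+uu_c$. As $v(uu_c)\geq r_1'$, the binomial theorem gives
\begin{equation}\label{eq: recenter}
W(a^c,r')\geq W(a,r').
\end{equation}

Consider the series in one variable
\[
\psi(T)=\frac{1}{P_\beta(a)u^{\beta_1}}\sum_{l\geq0}P_{(l,\beta')}(a)\,u^lT^l.
\]
By the choice of $\beta$, its coefficients lie in $\oo$, and its reduction modulo $\mathfrak{m}$ is a polynomial of degree exactly $\beta_1$. The coefficients also tend to $0$. Let $l_c$ be the order of vanishing of the reduction at the residue of $u_c$. These residues are distinct, so
\begin{equation}\label{eq: mult}
\sum_{c=1}^ql_c\leq\beta_1.
\end{equation}
The coefficient of $T^{l_c}$ in $\psi(u_c+T)$ is a unit. This coefficient equals
\[
\frac{P_{(l_c,\beta')}(a^c)\,u^{l_c}}{P_\beta(a)\,u^{\beta_1}}.
\]
Hence $v(P_{(l_c,\beta')}(a^c))+(l_c,\beta')\cdot r'=W(a,r')$. By \eqref{eq: recenter}, the exponent $(l_c,\beta')$ is optimal at $(a^c,r')$, and $W(a^c,r')=W(a,r')$.

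\textbf{Step 3.} We have $m(D^c)=m-1$ and $r_1'<q/\rho_1$. So the induction hypothesis applies to $D^c$, $a^c$, $r'$ and $(l_c,\beta')$. Since $g_1$ is independent of $z_1$, we have $F_1(D^c)=F_1(D)$ for each $c$. For $i\geq2$ we have $\sum_cF_i(D^c)=F_i(D)$. Using \eqref{eq: mult} and then \eqref{eq: move}, we obtain
\begin{align*}
\sum_{z\in D}\nu(z)V_P(z)&\leq\nu(D)W(a,r')+(m-1)\Big(\sum_cl_cF_1(D)+\sum_{i\geq2}\beta_iF_i(D)\Big)\\
&\leq\nu(D)\big(W(a,r')+(m-1)\,\beta\cdot s\big)\\
&\leq\nu(D)\big(W(a,r)+m\,\alpha\cdot s\big).\qedhere
\end{align*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ars} B. Arsovski, The $p$-adic Kakeya conjecture, J. Amer. Math. Soc. 37 (2024), 69--80.

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, On the multilinear restriction and Kakeya conjectures, Acta Math. 196 (2006), 261--302.

\bibitem{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, Geom. Funct. Anal. 21 (2011), 1239--1295.

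\bibitem{MT} H. Cairo, I. Gottlieb Fenves, V. Kova\v{c}, I. Oliveira, D. Zakharov and R. Zhang, Power loss for the local Mizohata--Takeuchi estimate on smooth hypersurfaces, arXiv:2611.22465.

\bibitem{CL} C.-H. Cho and J. Lee, Improved restriction estimate for hyperbolic surfaces in $\mathbb{R}^3$, J. Funct. Anal. 273 (2017), 917--945.

\bibitem{Dhar} M. Dhar, Maximal and $(m,\epsilon)$-Kakeya bounds over $\mathbb{Z}/N\mathbb{Z}$ for general $N$, preprint, 2022.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{EOT} J. Ellenberg, R. Oberlin and T. Tao, The Kakeya set and maximal conjectures for algebraic varieties over finite fields, Mathematika 56 (2010), 1--25.

\bibitem{GuthK} L. Guth, A short proof of the multilinear Kakeya inequality, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.

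\bibitem{Guth} L. Guth, A restriction estimate using polynomial partitioning, J. Amer. Math. Soc. 29 (2016), 371--413.

\bibitem{HW} J. Hickman and J. Wright, The Fourier restriction and Kakeya problems over rings of integers modulo $N$, Discrete Anal. (2018), Paper No. 11.

\bibitem{LT} J. Lubin and J. Tate, Formal complex multiplication in local fields, Ann. of Math. 81 (1965), 380--387.

\bibitem{NW} Z. Nie and A. Y. Wang, Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry, J. Combin. Theory Ser. A 134 (2015), 196--220.

\bibitem{OAI1} OpenAI, Diagonal Fourier extension for positively curved surfaces in three dimensions, preprint, September 2026.

\bibitem{OAI2} OpenAI, Local smoothing for the Euclidean wave equation, preprint, October 2026.

\bibitem{Sal} A. Salvatore, The Kakeya conjecture on local fields of positive characteristic, Mathematika 69 (2023), 1--16.

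\bibitem{Stein} E. M. Stein, Some problems in harmonic analysis, Harmonic analysis in Euclidean spaces, 1979, 3--20.

\bibitem{Tao} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, Duke Math. J. 96 (1999), 363--375.

\bibitem{Temur} F. Temur, The square function estimates for cones in arbitrary dimensions and elliptic quadrics, arXiv:2611.07085.

\bibitem{Wang} H. Wang, A restriction estimate in $\mathbb{R}^3$ using brooms, Duke Math. J. 171 (2022), 1749--1822.

\bibitem{WW} H. Wang and S. Wu, Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities, preprint, 2024.

\bibitem{XW} X. Wang, OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective, arXiv:2611.30274.

\end{thebibliography}
\end{document}
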